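\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\rmd}{{\rm d}}
\newcommand{\lo}{{\rm lo}}
\newcommand{\IC}{I_{\rm C}}
\newcommand{\IZ}{I_{\rm Z}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

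\title{Large Deviations for the Empirical Distribution of the Riemann Zeta Function and of Random Characteristic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the logarithm of the Riemann zeta function on a random interval of length $2\pi$ at height $T$, and the logarithm of the characteristic polynomial of the circular $\beta$ ensemble. Both have an asymptotically Gaussian empirical distribution, for which we prove large deviation principles. For the ensemble of size $N$, with any $\beta>0$, the speed is $\log N$, while deviations which call for a smaller variance have probability $\exp(-N^{J+o(1)})$, where $J$ is the exponent known from the branching random walk. For the zeta function the speed is $\log\log T\,\log\log\log T$, which exceeds the random matrix prediction by an unbounded factor. This holds on the critical line under the Riemann hypothesis, and unconditionally at distance $(\log\log T)^2/\log T$ from it. Further from the line we also obtain the second regime, again unconditionally.
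\end{abstract}

\section{Introduction and Results}
\subsection{Setup}
We study the empirical distribution of two random functions $X$ on $[0,2\pi]$. Let $m$ be normalized Lebesgue measure on this interval. For a function $g$ we write $\cL(g)$ for its law under $m$, $\|g\|_r$ for its norm in $L^r(m)$, and $\wh g(\xi):=\int g(h)e^{-i\xi h}m(\rmd h)$ for $\xi\in\bbR$. Fix a complex number $\omega$ with $|\omega|=1$. The choices $\omega=1$ and $\omega=-i$ below give the log-modulus and the argument.

\medskip\noindent{\bf Model Z.} Let $\tau$ be uniform on $[T,2T]$ and set
\begin{equation}
X(h):=\sqrt2\,\Re\big(\omega\log\zeta(\sigma+i\tau+ih)\big)\,,
\end{equation}
where the logarithm is continued horizontally from $+\infty$. We always impose one of the following assumptions, which also introduce a large parameter $N$.

\smallskip
\noindent{\bf (A1)} The Riemann hypothesis holds, $\sigma=1/2$ and $N=\log T$.\\
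{\bf (A2)} $\sigma=1/2+1/N$, where $N=N(T)\to\infty$ and $N\le \log T/(\log\log T)^2$.\\
{\bf (A3)} As in (A2), and moreover $N\le(\log T)^{1/3}$.

\medskip\noindent{\bf Model C.} Fix $\beta>0$. Let $\theta_1,\dots,\theta_N$ have joint density proportional to $\prod_{j<l}|e^{i\theta_j}-e^{i\theta_l}|^\beta$, and set
\begin{equation}
X(h):=\sqrt\beta\,\Re\Big(\omega\sum_{j=1}^N\log\big(1-e^{i(h-\theta_j)}\big)\Big)\,.
\end{equation}
For $\beta=2$ the $e^{i\theta_j}$ are the eigenvalues of a Haar unitary matrix.

\medskip
In both models we put $n:=\log N$ and define the \emph{empirical distribution}
\begin{equation}
\mu:=\cL(X/\sqrt n)\,.
\end{equation}
Let $\nu_s$ be the centered Gaussian law of variance $s$ and $\nu:=\nu_1$. The central limit theorems of Selberg~\cite{Sel} and of Keating and Snaith~\cite{KS} say that $\bbE\mu\Rightarrow\nu$. Their two-point versions~\cite{Bou,HKO,Ryc} show that $\mu\Rightarrow\nu$ in probability. Thus the Gaussian law is already visible in a single interval, or in a single matrix. Our goal is to determine how rarely this fails.

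The same question has been studied for the branching random walk with $n$ generations, which serves as the standard model for both fields (see~\cite{FHK} and the work following it). Louidor and Perkins~\cite{LP} found that the fraction of particles in a set deviates by one of two mechanisms, a shift or a dilation, and computed the cost of each. Louidor and Tsairi~\cite{LT} treated general reproduction laws and Chen and He~\cite{CH} unbounded steps. Recently Zhang and Zhu~\cite{ZZ} proved a large deviation principle for this fraction on regular trees. All of these works use the independence of different subtrees, which has no exact counterpart here. For our two models, deviations of the value at one point have been studied extensively, see e.g.~\cite{AB,HH,HKO,MN}, but we know of no large deviation result for $\mu$.

We now define the rate functions. Let $\cM$ be the compact space of sub-probability measures on $\bbR$ with the vague topology, and $\cP\subset\cM$ the probability measures. On $\cP$ this is the weak topology. We use the metric
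$d(\rho,\rho'):=\sum_{j\ge1}2^{-j}|\int\varphi_j\,\rmd(\rho-\rho')|$,
where $\varphi_j\in C_c^\infty(\bbR)$ satisfy $|\varphi_j|,|\varphi_j'|\le1$ and span a dense subspace of $C_0(\bbR)$. For an integer $q\ge1$, let $\cT_q$ be the set of real trigonometric polynomials $f$ with $\wh f(k)=0$ for all integers $|k|<q$, and let
\[
\cE(f):=\sum_{k\in\bbZ}|k|\,|\wh f(k)|^2 .
\]
For $\rho\in\cP$ we set
\begin{align}
\IC(\rho)&:=\lim_{\delta\downarrow0}\ \inf\big\{\cE(f):\ f\in\cT_1,\ d(\nu*\cL(f),\rho)<\delta\big\}\,,\\
\IZ(\rho)&:=\lim_{\delta\downarrow0}\ \inf\big\{\cE(f)/q:\ q\ge1,\ f\in\cT_q,\ d(\nu*\cL(f),\rho)<\delta\big\}\,,
\end{align}
and for $\rho\in\cM$,
\begin{equation}
J(\rho):=\inf\big\{u\in[0,1]:\ \rho=\nu_{1-u}*\rho'\text{ for some }\rho'\in\cM\big\}\,.
\end{equation}
The functions $\IC$ and $\IZ$ are lower semicontinuous by construction. Since $\|f\|_2^2\le\cE(f)/q$ on $\cT_q$, they vanish only at $\nu$, and
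\begin{equation}\label{e:var}
\IC(\rho)\ge\IZ(\rho)\ge\int x^2\rho(\rmd x)-1\,.
\end{equation}
In particular their level sets are compact. We also have:

\begin{prop}\label{p:rate}
The function $\IZ$ is convex, and $\IZ(\nu_s)=s-1$ for all $s\ge1$.
\end{prop}

Our main results are the following two theorems.

\begin{thm}\label{t:1}
In Model Z, under {\rm(A1)} or {\rm(A2)}, $\mu$ satisfies the large deviation principle on $\cP$ with speed $n\log n$ and good rate function $\IZ$. In Model C, for every $\beta>0$, it does so with speed $n$ and good rate function $\IC$.
\end{thm}

\begin{thm}\label{t:2}
Consider Model C with any $\beta>0$, or Model Z under {\rm(A3)}. Let $u\in(0,1)$, let $F\subset\cM$ be closed with $\inf_FJ>u$, and let $G\subset\cM$ be open with $\inf_GJ<u$. Then for all large $N$,
\begin{equation}
\bbP(\mu\in F)\ \le\ \exp(-N^u)\ \le\ \bbP(\mu\in G)\,.
\end{equation}
\end{thm}

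To recover the form of the results in~\cite{LP,LT}, let $A\neq\emptyset$ be a finite union of nondegenerate intervals and let $\alpha_A:=\sup_x\nu(A-x)$. Write $(s_n,I)$ for $(n\log n,\IZ)$ or $(n,\IC)$, according to the model, and set
\[
I(A,\alpha):=\inf\{I(\rho):\rho(A)\ge\alpha\}\,,\qquad
\wt J(A,\alpha):=\inf\Big\{u\in[0,1):\ \sup_x\nu_{1-u}(A-x)\ge\alpha\Big\}\,.
\]
The second function is the one which appears in~\cite{LP,LT}.

\begin{cor}\label{c:sets}
{\rm(a)} In the setting of Theorem~\ref{t:1}, if $\nu(A)<\alpha<\alpha_A$ and $I(A,\cdot)$ is continuous at $\alpha$, then
\[
-s_n^{-1}\log\bbP\big(\mu(A)\ge\alpha\big)\longrightarrow I(A,\alpha)\in(0,\infty)\,.
\]
In Model Z the continuity holds at every such $\alpha$.

\noindent{\rm(b)} In the setting of Theorem~\ref{t:2}, if $\alpha_A<\alpha<1$, then
\[
n^{-1}\log\big[-\log\bbP\big(\mu(A)\ge\alpha\big)\big]\longrightarrow\wt J(A,\alpha)\in(0,1)\,.
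\]
\end{cor}

\subsubsection{Remarks}
The usual dictionary~\cite{KS,FHK} matches an interval of length $2\pi$ at height $T$ with a unitary matrix of size $N\approx\log T$. Theorem~\ref{t:1} shows that for the present question this dictionary predicts the wrong speed, namely $\log\log T$ in place of $\log\log T\log\log\log T$. In the regime of Theorem~\ref{t:2} the two models agree again. None of the rate functions depends on $\beta$ or $\omega$.

\subsection{Three Examples}
\subsubsection{A Biased Sign}
Take $A=(0,\infty)$ and $\alpha\in(1/2,1)$. Under the Riemann hypothesis, the set of $t\in[T,2T]$ such that $|\zeta(\frac12+i\,\cdot)|>1$ on at least a fraction $\alpha$ of $[t,t+2\pi]$ has measure
\[
T\,(\log T)^{-(\IZ(A,\alpha)+o(1))\log\log\log T}\,.
\]
The same holds with the condition $\Im\log\zeta>0$. In Model C the corresponding probability is $N^{-\IC(A,\alpha)+o(1)}$, for all but countably many $\alpha$.

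\subsubsection{Increased Variance}
Let $s>1$. By Proposition~\ref{p:rate}, under (A1) or (A2),
\[
\bbP\big(d(\mu,\nu_s)<\delta\big)=\exp\big(-(s-1+o(1))\,n\log n\big)
\]
as $T\to\infty$ and then $\delta\to0$. This is the proportion of intervals on which Selberg's theorem appears to hold with $s$ times the correct variance.

\subsubsection{Decreased Variance}
For $s<1$ we have $J(\nu_s)=1-s$. In the setting of Theorem~\ref{t:2} the same probability is therefore $\exp(-N^{1-s+o(1)})$. Similarly, for $0<a<a'$, the event that $\mu([-a,a])\ge\nu([-a',a'])$ has probability $\exp(-N^{1-(a/a')^2+o(1)})$.

\subsection{Discussion}
\subsubsection{Optimal Strategies}
Frequencies of order $e^j$ play the part of generation $j$. In Model Z the prime $p$ has frequency $\log p$. The two strategies of~\cite{LP} then take the following form. In a \emph{shift}, the lowest frequencies produce a profile $\sqrt n f$ and the others behave typically, so that $\mu\approx\nu*\cL(f)$. In Model C this costs $n\cE(f)$, which is the analogue of the tree energy in~\cite{ZZ}. In a \emph{dilation}, all frequencies up to $N^u$ are also kept small. This costs $N^{u+o(1)}$ and gives $\mu\approx\nu_{1-u}*\cL(f)$.

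For the zeta function the cheapest shifts are not available. The primes $p\le n$ contribute at most $\sum_{p\le n}p^{-1/2}=o(\sqrt n)$, whatever their phases. A profile of height $\sqrt n$ must therefore use frequencies above $\log n$. This is the source both of the factor $\log n$ in the speed and of the spectral gap in $\IZ$. The saturation of small primes is familiar from one-point tail estimates, see e.g.~\cite{EIM}. Here it forces the profile to oscillate, and so changes the variational problem.

\subsubsection{Decoupling of the High Frequencies}
To see that nothing is cheaper, one must show that the frequencies above $K$ act on the empirical distribution as a Gaussian convolution, up to a probability which is exponentially small in $K$. In Model C we obtain this from the loop equations, read as an approximate Gaussian integration by parts formula. Their use under tilted measures goes back to Johansson~\cite{Joh}. Stein's method was applied to linear statistics of this ensemble in~\cite{Webb}, and the passage from a Stein identity to concentration follows Chatterjee~\cite{Cha}. The additional observation here is that the nonlinear term is bounded in $L^1(m)$ by the energy per particle. This is negligible on the scale $\sqrt n$, and it remains so under any tilt of size $e^{O(N)}$.

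\subsubsection{Role of the Assumptions}
The Riemann hypothesis is used only in Lemma~\ref{l:approx}, where under (A2) a zero density estimate replaces it. We do not prove Theorem~\ref{t:2} on the critical line. To detect a probability $\exp(-N^u)$ our method needs moments of order at least $N^u$, and mean value estimates do not supply these for the primes with $\log p>N^{-u}\log T$. Assumption (A3) makes such primes negligible. We do not claim that the exponent $1/3$ is optimal.

\subsubsection{Organization of paper}
Section~\ref{s:2} collects estimates for sums over primes and for the circular ensemble. Section~\ref{s:3} treats the high frequencies. Theorems~\ref{t:1} and~\ref{t:2} are proved in Sections~\ref{s:4} and~\ref{s:5}, and the remaining statements in Section~\ref{s:6}. Positive constants $c,C$ may depend on all fixed parameters, but not on $N$ or $T$, which are always taken large. For a vector $v$ we write $|v|$ for its Euclidean norm.

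\section{Technical Lemmas}\label{s:2}
\subsection{Sums over Primes}
We use the prime number theorem in the form
\begin{equation}\label{e:pnt}
\sum_{\log p\le\xi}\frac{\log p}{p}=\xi+c_0+e(\xi)\,,\qquad \xi\geq 0\,,
\end{equation}
where $c_0$ is a constant and $e$ is bounded and tends to $0$. The first lemma is a Bessel inequality with an asymptotically sharp constant. See~\cite{OS} for inequalities of this kind.

\begin{lem}\label{l:bessel}
There is a bounded function $\varepsilon$ on $[0,\infty)$, vanishing at infinity, such that for all $g\in L^2(m)$ and all finitely supported $v=(v_p)$,
\[
\sum_{\log p>x}\frac{\log p}{p}|\wh g(\log p)|^2\le(1+\varepsilon(x))\|g\|_2^2\,,\qquad
\Big\|\sum_{\log p>x}v_p\sqrt{\tfrac{\log p}{p}}\,p^{\pm ih}\Big\|_2^2\le(1+\varepsilon(x))|v|^2\,.
\]
\end{lem}
\begin{proof}
Let $\phi:=|\wh g|^2$. By Plancherel's theorem $\int_\bbR\phi=\|g\|_2^2$ and $\sup\phi\le\int_\bbR|\phi'|\le4\pi\|g\|_2^2$. By~\eqref{e:pnt} and integration by parts, the first sum is at most $\int\phi+2\sup_{\xi\ge x}|e(\xi)|\int|\phi'|$. The second inequality follows by duality and conjugation.
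\end{proof}

Given $1\le L\le\frac1{20}\log T$, define
\begin{equation}\label{e:Y}
U_p:=\omega p^{-i\tau},\qquad a_p:=p^{-\sigma}\min\Big\{1,\Big(2-\frac{\log p}{L}\Big)^+\Big\},\qquad
Y(h):=\sqrt2\,\Re\sum_pa_pU_p\,p^{-ih}\,.
\end{equation}

\begin{lem}\label{l:approx}
Under {\rm(A1)}, $\|X-Y\|_1\le CL^{-1}\log T$ for every value of $\tau$. Under {\rm(A2)},
$\|X-Y\|_1\le C+Ce^{-L/(2N)}L^{-1}\log T$ outside an event of probability at most $CT^{-1/(8N)}\log T$.
\end{lem}
\begin{proof}
Selberg's formula~\cite[Theorem 14.20]{Tit} states that, unconditionally,
\[
\frac{\zeta'}{\zeta}(s)=-\sum_{l\ge2}\frac{\Lambda(l)}{l^s}\min\Big\{1,\Big(2-\frac{\log l}L\Big)^+\Big\}
+\frac{e^{2L(1-s)}-e^{L(1-s)}}{L(1-s)^2}+\sum_\varrho\frac{e^{L(\varrho-s)}-e^{2L(\varrho-s)}}{L(s-\varrho)^2}\,,
\]
where $\Lambda$ is von Mangoldt's function and $\varrho$ runs over all zeros. We integrate from $\sigma+it$ to $+\infty+it$, where $t=\tau+h$. The primes produce $Y$. The pole, the trivial zeros and the powers $p^j$ with $j\ge3$ contribute $O(1)$. The squares contribute $O(1)$ in $L^2(m)$, by Lemma~\ref{l:bessel} on two consecutive intervals and the convergence of $\sum_p(p\log p)^{-1}$.

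For a nontrivial zero put $x_0:=L(\sigma-\Re\varrho)$ and $y:=L(t-\Im\varrho)$. With $w=x+iy$, its contribution is at most
\[
C\int_{x_0}^\infty\max\{e^{-x},e^{-2x}\}\frac{\min\{2,|w|\}}{|w|^2}\,\rmd x\le C\max\{e^{-x_0},e^{-2x_0}\}\log(1+y^{-2})\,.
\]
The $L^1(m)$ norm of this bound is at most
\begin{equation}\label{e:zero}
\frac{C\max\{e^{-x_0},e^{-2x_0}\}}{L\,(1+(\tau-\Im\varrho)^2)}\,.
\end{equation}
The sum of $(1+(\tau-\Im\varrho)^2)^{-1}$ over the nontrivial zeros is $O(\log T)$. Under (A1) we have $x_0=0$, and the claim follows.

Under (A2) let $\sigma_0:=\frac12+\frac1{2N}$. Zeros with $\Re\varrho\le\sigma_0$ have $x_0\ge L/(2N)$ and give the stated term. For the others, the maximum in~\eqref{e:zero} is at most $e^{2L(\Re\varrho-\sigma_0)}\le T^{1/20}$, so those with $|\Im\varrho|>3T$ contribute $O(1)$. By Selberg's density theorem~\cite[Theorem 9.19(C)]{Tit}, for $x\ge1/2$ at most $CT^{1-(x-1/2)/4}\log T$ zeros have $\Re\varrho>x$ and $|\Im\varrho|\le3T$. Since $2L\le\frac1{10}\log T$, partial summation bounds the expected contribution of the remaining zeros by
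\[
\frac CT\sum_{\Re\varrho>\sigma_0,\ |\Im\varrho|\le3T}e^{2L(\Re\varrho-\sigma_0)}\le CT^{-1/(8N)}\log T\,.
\]
Markov's inequality completes the proof.
\end{proof}

Let $\bbP^*$ be the law under which the $U_p$ are independent and uniform on the unit circle. We need three standard facts about it. The first follows by comparing Taylor coefficients. The other two follow by tensorization from the hypercontractive and logarithmic Sobolev inequalities on the circle~\cite{Wei}.
\begin{itemize}
\item[(F1)] The Laplace transform and the even moments of $\Re\sum v_pU_p$ are at most those of $\nu_{|v|^2/2}$.
\item[(F2)] A polynomial $R$ of degree $j$ in $(U_p,\overline U_p)$ satisfies $\bbE^*|R|^{2k}\le\big((2k)^j\,\bbE^*|R|^2\big)^k$.
\item[(F3)] If $R$ is a real $\ell$-Lipschitz function of the arguments of the $U_p$, for the Euclidean distance, then $\bbE^*(R-\bbE^*R)^{2k}\le(Ck\ell^2)^k$.
\end{itemize}
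The next lemma compares $\bbP$ with $\bbP^*$. We write $[R]$ for the sum of the moduli of the coefficients of a polynomial $R$. Note that $[RR']\le[R][R']$.

\begin{lem}\label{l:transfer}
Let $D,\ell\ge1$ satisfy $D\ell\le\frac1{10}\log T$, and consider only primes with $\log p\le\ell$.
\begin{enumerate}
\item If $R$ has degree at most $D$ and $[R]\le T^{1/2}$, then $|\bbE R-\bbE^*R|\le T^{-1/3}$.
\item If $D$ is even and $S=\Re\sum v_pU_p$ with $|v|^2\le D/50$, then $|\bbE e^{iS}-\bbE^*e^{iS}|\le Ce^{-D}$.
\end{enumerate}
\end{lem}
\begin{proof}
A nonconstant monomial has mean zero under $\bbP^*$. Under $\bbP$ it is a unimodular multiple of $(l/l')^{i\tau}$, with distinct integers $l,l'\le T^{1/10}$, so its mean is $O(T^{-9/10})$. This gives part~1.

For part~2, replace $e^{iS}$ by its Taylor polynomial of degree $D-1$. The error is at most $S^D/D!$, and by (F1),
$\bbE^*S^D/D!\le(|v|^2/4)^{D/2}/(D/2)!\le e^{-D}$.
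Since $[S]\le\sqrt De^{\ell/2}$, we have $\sum_{j\le D}[S]^j/j!\le T^{1/2}$. So part~1 applies to the Taylor polynomial and to $S^D/D!$. Finally $T^{-1/3}\le e^{-D}$.
\end{proof}

\subsection{The Circular Ensemble}
Put $w_j:=e^{-i\theta_j}$, $t_k:=\sum_jw_j^k$ and $\partial_j:=\partial/\partial\theta_j$. Define the regularized energy
\[
\cH:=\sum_{k\ge1}e^{-k/N}|t_k|^2/k\,.
\]

\begin{lem}\label{l:energy}
If $\bbQ\propto e^F\bbP$ with $|F|\le C_0N+\beta\cH/8$, then $\bbE_\bbQ\cH\le CN$, where $C=C(\beta,C_0)$.
\end{lem}
\begin{proof}
We have $\cH=-\sum_{j,l}\log|1-e^{-1/N}w_j\overline w_l|$. The elementary inequality
\begin{equation}\label{e:elem}
|1-xe^{it}|\ge\sqrt x\,|1-e^{it}|\,,\qquad 0<x<1\,,
\end{equation}
gives $\cH\le N\log N+CN-2\sum_{j<l}\log|w_j-w_l|$. The normalizing constant of the ensemble with respect to $m^{\otimes N}$ is Dyson's integral $\Gamma(1+\beta N/2)/\Gamma(1+\beta/2)^N\ge N^{\beta N/2}e^{-CN}$. Hence $\bbE e^{\beta\cH/2}\le e^{CN}$. By Jensen's inequality $\bbE\cH\le CN$ and $\bbE e^F\ge e^{-CN}$. So $\bbE_\bbQ e^{\beta\cH/4}\le e^{CN}$, and we apply Jensen's inequality once more.
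\end{proof}

For $|z|<1$ let $\Phi(z):=\prod_j(1-zw_j)$, with $\log\Phi(0)=0$. For $0<r_1<1$ define
\[
X_{r_1}(h):=\sqrt\beta\,\Re\big(\omega\log\Phi(r_1e^{ih})\big)\,,\qquad
\cD_{r_1,h}:=\frac2{\sqrt\beta N}\sum_j\Im\big(\omega\log(1-r_1e^{ih}w_j)\big)\,\partial_j\,.
\]
From now on $N':=Nn^{-1/4}$ and $r:=e^{-1/N'}$.

\begin{lem}\label{l:loop}
Let $W(z):=\sum_{k\ge1}t_kz^k$ and, with $z=r_1e^{ih}$,
\[
R_{r_1}(h):=\frac{\sqrt\beta}N\Re\Big(\omega\int_0^1W(xz)^2\frac{\rmd x}x+\omega\big(\tfrac2\beta-1\big)W(z)\Big)\,.
\]
Then for every smooth real function $F$ on the torus,
\begin{equation}\label{e:ibp}
\bbE\big[FX_{r_1}(h)\big]=\bbE\big[\cD_{r_1,h}F\big]+\bbE\big[FR_{r_1}(h)\big]\,.
\end{equation}
Moreover, with $\Theta:=1+\cH/N$ and $C=C(\beta)$, for all $r_1,r_2\le r$ and $V\in\bbR^N$,
\begin{gather}
\|R_{r_1}\|_1\le C\Theta\,,\qquad
\big\|\cD_{r_1,h}X_{r_2}(h)+\log(1-r_1r_2)\big\|_2\le Cn^{7/8}\Theta\,,\label{e:b1}\\
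\Big\|\sum_jV_j\partial_jX_{r_1}\Big\|_2\le CN\Theta\max_j|V_j|\,,\label{e:b2}\\
m\big(|X-X_r|>x\big)\le Cn^{1/4}/x\quad\text{for all }x>0\,.\label{e:b3}
\end{gather}
\end{lem}
\begin{proof}
Symmetrizing in $j$ and $l$ gives
$\sum_{j\ne l}w_j^k\cot\frac{\theta_j-\theta_l}2=-i\big(Nt_k+\sum_{l=1}^{k-1}t_lt_{k-l}-kt_k\big)$.
The density is absolutely continuous in each angle, so integration by parts yields the loop equation
\[
\bbE\Big[F\Big(t_k+\frac1N\sum_{l=1}^{k-1}t_lt_{k-l}+\frac{2/\beta-1}N\,kt_k\Big)\Big]=-\frac{2i}{\beta N}\,\bbE\sum_jw_j^k\partial_jF\,.
\]
Multiply by $-\sqrt\beta\,\omega z^k/k$, sum over $k$ and take real parts. This is~\eqref{e:ibp}.

Since $ke^{-k/N'}\le N'$ and $k(n+\log k)^2e^{-k/N'}\le Cn^2N'$, we have
\begin{equation}\label{e:tk}
\sum_kr^{2k}|t_k|^2\le N'\cH\,,\qquad\sum_kr^{2k}(n+\log k)^2|t_k|^2\le Cn^2N'\cH\,.
\end{equation}
By Parseval's identity, $\int_0^1\|W(xr_1e^{ih})\|_2^2\,\rmd x/x=\sum_kr_1^{2k}|t_k|^2/(2k)\le\cH$. Together with~\eqref{e:tk} this bounds $\|R_{r_1}\|_1$.

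Next, differentiation gives
\begin{equation}\label{e:kernel}
\cD_{r_1,h}X_{r_2}(h')=\frac2N\sum_j\sum_{k,l\ge1}\frac{r_1^kr_2^l}k\,\Im\big(\omega e^{ik(h-\theta_j)}\big)\Im\big(\omega e^{il(h'-\theta_j)}\big)\,.
\end{equation}
For $h'=h$ this has the form $N^{-1}\sum_j\kappa(h-\theta_j)$, where $\wh\kappa(0)=-\log(1-r_1r_2)$ and, for $l\ge1$,
\[
|\wh\kappa(\pm l)|\le Cr^l\Big(\sum_{k<l}\frac1k+\sum_{k\ge1}\frac{r^{2k}}k\Big)\le Cr^l(n+\log l)\,.
\]
By~\eqref{e:tk}, the square of the second norm in~\eqref{e:b1} is at most $Cn^2N'\cH/N^2\le Cn^{7/4}\Theta$.

For~\eqref{e:b2}, let $P(t):=\sum_{k\in\bbZ}r^{2|k|}e^{ikt}$, which is positive. By Parseval's identity, the square of the left side is at most
\[
C\sum_{j,l}V_jV_lP(\theta_j-\theta_l)\le C\max_j|V_j|^2\Big(N^2+2\sum_{k\geq 1}r^{2k}|t_k|^2\Big)\,,
\]
and we use~\eqref{e:tk} again.

Finally, $\log|\Phi(e^{ih})|-\log|\Phi(re^{ih})|$ has mean zero under $m$, and by~\eqref{e:elem} it is at most $N/(2N')$. Its $L^1$ norm is thus at most $n^{1/4}$. Kolmogorov's weak type inequality for the conjugate function gives~\eqref{e:b3}.
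\end{proof}

\section{Decoupling of the High Frequencies}\label{s:3}
\subsection{The Circular Ensemble}
For $K\ge2$ put $s:=e^{-1/K}$ and $X^\lo:=X_s$.

\begin{prop}\label{p:C}
For every $\delta>0$ there is $c=c(\beta,\delta)>0$ with the following property. If $K=K(N)\ge2$ and $n^{-1}\log K\to u\in[0,1)$, then for all large $N$,
\[
\bbP\Big(d\big(\mu,\ \nu_{1-u}*\cL(X^\lo/\sqrt n)\big)>\delta\Big)\le\exp\big(-c\,nK/\log K\big)\,.
\]
\end{prop}
\begin{proof}
Let $x:=X_s/\sqrt n$ and $y:=(X_r-X_s)/\sqrt n$. By~\eqref{e:b3} we may replace $\mu$ with $\cL(x+y)$. By the definition of $d$, it is then enough to bound $\bbP(|\Delta|>\delta)$ for a fixed $\varphi\in C_c^\infty(\bbR)$, where
\[
\Delta:=\int\big[\varphi(x+y)-(\varphi*\nu_{1-u})(x)\big]\rmd m\,.
\]
Constants in this proof depend only on $\beta$ and $\varphi$. The function
$\Psi(x,y):=\int_0^1(\varphi'*\nu_{(1-u)(1-t^2)})(x+ty)\,\rmd t$
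is bounded, has bounded derivatives, and solves Stein's equation
\[
y\Psi-(1-u)\partial_y\Psi=\varphi(x+y)-(\varphi*\nu_{1-u})(x)\,.
\]
For $|a|\le N$ let $\bbE_a$ denote expectation under the law proportional to $e^{a\Delta}\bbP$. Since $\Delta$ is bounded, Lemma~\ref{l:energy} gives $\bbE_a\Theta\le C$. Put $\cD_h:=(\cD_{r,h}-\cD_{s,h})/\sqrt n$. Apply~\eqref{e:ibp} at the radii $r$ and $s$ to $F=\Psi(x(h),y(h))e^{a\Delta}$, subtract, and integrate over $h$. This gives
\begin{equation}\label{e:stein}
\bbE_a\Delta=\bbE_a\int\Big[\Psi\,\frac{R_r-R_s}{\sqrt n}+\partial_x\Psi\,\cD_hx(h)+\partial_y\Psi\,\big(\cD_hy(h)-(1-u)\big)\Big]\rmd m
+a\,\bbE_a\sum_jV_j\partial_j\Delta\,,
\end{equation}
where
\[
V_j:=\frac2{\sqrt{\beta n}\,N}\int\Psi(x(h),y(h))\,\Im\Big(\omega\log\frac{1-re^{ih}w_j}{1-se^{ih}w_j}\Big)m(\rmd h)\,.
\]
By~\eqref{e:b1}, up to errors of $L^2(m)$ norm at most $Cn^{-1/8}\Theta$, the functions $\cD_hx(h)$ and $\cD_hy(h)$ are equal to
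\[
\frac1n\log\frac{1-s^2}{1-rs}=O(1/n)\qquad\text{and}\qquad\frac1n\log\frac{(1-rs)^2}{(1-r^2)(1-s^2)}=1-u+o(1)\,.
\]
Using also the bound on $R_r$ and $R_s$, we see that the first term in~\eqref{e:stein} is $o(1)$, uniformly in $|a|\le N$.

For the second term, note that
\[
\Big\|\log\frac{1-re^{ih}}{1-se^{ih}}\Big\|_1\le\int_s^1\Big\|\frac1{1-te^{ih}}\Big\|_1\rmd t\le C\int_s^1\log\frac e{1-t}\,\rmd t\le\frac{C\log K}K\,.
\]
Thus $|V_j|\le C\log K/(\sqrt nNK)$. By the chain rule and~\eqref{e:b2}, $|\sum_jV_j\partial_j\Delta|\le C\Theta\log K/(nK)$. Since $\bbE_a\Delta$ is the derivative of $\log\bbE e^{a\Delta}$, we conclude that
\[
\log\bbE e^{a\Delta}\le o(1)|a|+C_1a^2\log K/(nK)\,,\qquad|a|\le N\,.
\]
The values $a=\pm\delta nK/(4C_1\log K)$ are admissible because $u<1$. Chebyshev's inequality now gives
$\bbP(|\Delta|>\delta)\le2\exp(-\delta^2nK/(8C_1\log K))$.
\end{proof}

\subsection{The Zeta Function}
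Let $K_*:=\exp(n^{9/10})$. For any choice of $L$ we write $Y=Y_1+Y_2$, where $Y_1$ contains the primes with $\log p\le K_*$. Near the critical line only about $n^{1/4}$ moments of $Y_2$ are accessible. This suffices for Theorem~\ref{t:1}, because each moment gains a power of $K_*$.

\begin{prop}\label{p:Z1}
Assume {\rm(A1)} or {\rm(A2)}, and let $L=n^{-1/4}\log T$ and $\delta>0$. With probability at least $1-\exp(-n^{11/10})$ we have $\|X-Y\|_1\le Cn^{1/4}$ and
\[
d\big(\cL(g+Y_2/\sqrt n),\ \nu*\cL(g)\big)\le\delta\qquad\text{for all $n$-Lipschitz }g:[0,2\pi]\to\bbR\,.
\]
\end{prop}
\begin{proof}
By Lemma~\ref{l:approx}, the first claim fails with probability at most $e^{-n^2/9}$. For the second, let $y:=Y_2/\sqrt n$ and divide $[0,2\pi]$ into $\lceil n^2\rceil$ equal cells. On each cell $g$ varies by at most $2\pi/n$. It is therefore enough that the law of $y$ on every cell be within $\delta/2$ of $\nu$ in the bounded Lipschitz distance.

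By Mertens' theorem $\sum_{\log p>K_*}a_p^2=(1+o(1))n$. Under $\bbP^*$ the variance of $y(h)$ thus tends to $1$. The joint cumulants of $y$ of any fixed order greater than two are $O(\sum_{\log p>K_*}p^{-3/2})=O(e^{-K_*/2})$. So the moments $\bbE^*y(h)^j$, which do not depend on $h$, converge to those of $\nu$. As $\nu$ is determined by its moments, it remains to prove that for fixed $j\geq 1$ and $\epsilon>0$, uniformly over the cells $B$,
\begin{equation}\label{e:cell}
\bbP(|R|>\epsilon)\le\exp(-cn^{23/20})\,,\qquad\text{where }R:=\frac1{m(B)}\int_B(y^j-\bbE^*y^j)\,\rmd m\,.
\end{equation}

Let $\kappa(h):=n^{-1}\sum_{\log p>K_*}a_p^2\cos(h\log p)$ be the covariance function of $y$ under $\bbP^*$. By the moment-cumulant formula, the covariance of $y(h)^j$ and $y(h')^j$ is at most $C(|\kappa(h-h')|+e^{-K_*/2})$ in absolute value. Lemma~\ref{l:bessel} gives $\|\kappa(\cdot-h')\|_2^2\le C\sum_{\log p>K_*}(p\log p)^{-1}\le C/K_*$. Hence $\bbE^*R^2\le Cn^4K_*^{-1/2}$.

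Take $k:=\lfloor n^{1/4}/(40j)\rfloor$. By (F2), $\bbE^*R^{2k}\le K_*^{-k/3}$. Lemma~\ref{l:transfer} applies to $R^{2k}$ with $D=2kj$ and $\ell=2L$, since $[R^{2k}]\le(Ce^L)^{2kj}\le T^{1/2}$. Therefore $\bbP(|R|>\epsilon)\le\epsilon^{-2k}(K_*^{-k/3}+T^{-1/3})$, which implies~\eqref{e:cell}.
\end{proof}

Under (A3) many more moments are available. For $u\in(0,1)$ we then take
\begin{equation}\label{e:param}
K:=N^u\,,\qquad D:=2\lceil nK^2\rceil\,,\qquad L:=\frac{\log T}{20D}\ \ge\ \frac{N^{3-2u}}{50n}\,,
\end{equation}
and let $X^\lo$ be the part of $Y$ formed by the primes with $\log p\le K$.

\begin{prop}\label{p:Z2}
Under {\rm(A3)}, for every $\delta>0$ and all large $N$,
\[
\bbP\Big(d\big(\mu,\ \nu_{1-u}*\cL(X^\lo/\sqrt n)\big)>\delta\Big)\le e^{-K}\,.
\]
\end{prop}
\begin{proof}
By Lemma~\ref{l:approx} and~\eqref{e:param}, $\|X-Y\|_1\le C$ outside an event of probability $e^{-N}$. By uniform approximation, it suffices to show that $\bbP(|\Delta|>\delta)\le e^{-2K}$, where
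\[
\Delta:=\int\big[\varphi(Y/\sqrt n)-(\varphi*\nu_{1-u})(X^\lo/\sqrt n)\big]\rmd m
\]
and $\varphi$ is a fixed real function whose Fourier transform is smooth and compactly supported.

We first work under $\bbP^*$ and condition on the $U_p$ with $\log p\le K$. Since $\sum_{\log p>K}a_p^2=(1-u)n+O(1)$, the central limit theorem shows that the conditional mean of $\Delta$ is $o(1)$, uniformly in the conditioning. With $g:=\varphi'(Y/\sqrt n)$, the squared gradient of $\Delta$ in the remaining arguments is at most
\[
\frac2n\sum_{\log p>K}\frac{|\wh g(\log p)|^2}p\le\frac C{nK}\,,
\]
by Lemma~\ref{l:bessel}. For $k:=\lceil K\rceil$, (F3) then gives $(\bbE^*\Delta^{2k})^{1/(2k)}=o(1)$.

By Fourier inversion, $\Delta^{2k}$ is an integral of functions $\exp(i\Re\sum v_pU_p)$ with $|v|\le Ck$, against a complex measure of total variation at most $C^k$. As $k^2=o(D)$, part~2 of Lemma~\ref{l:transfer} gives $|\bbE\Delta^{2k}-\bbE^*\Delta^{2k}|\le C^ke^{-D}$. So $(\bbE\Delta^{2k})^{1/(2k)}=o(1)$ as well, and Markov's inequality finishes the proof.
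\end{proof}

\section{Proof of Theorem~\ref{t:1}}\label{s:4}
A closed set which misses a level set of $I$ is at positive distance from it, by compactness. In view of this and the definition of $I$, it is enough to prove, for all $\lambda,\delta>0$, that
\begin{align}
\limsup\ s_n^{-1}\log\bbP\big(d(\mu,\{I\le\lambda+\delta\})>4\delta\big)&\le-\lambda\,,\label{e:U}\\
\liminf\ s_n^{-1}\log\bbP\big(d(\mu,\nu*\cL(f))\le4\delta\big)&\ge-\cE(f)/q\qquad(f\in\cT_q)\,,\label{e:L}
\end{align}
where in Model C only $q=1$ is considered. We often use that $d(\cL(g),\cL(g'))\le\|2\wedge|g-g'|\|_1$. The same bound holds after convolving both laws with $\nu_s$.

\subsection{The Zeta Function}
Write $b:=\log n$. In the next two lemmas $L$ is arbitrary in $[K_*,\frac1{20}\log T]$. The first one shows that $Y_1/\sqrt n$ is close to a profile with a spectral gap and bounded energy.

\begin{lem}\label{l:upper}
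Let $\lambda,\delta>0$ and $q:=\lfloor b-\sqrt b\rfloor$, and let $\chi:(0,2\pi)\to[0,1]$ be smooth with compact support. Outside an event of probability $\exp(-(\lambda-o(1))nb)$, there is an $n$-Lipschitz $f\in\cT_q$ with
\[
\cE(f)/q\le\lambda+\delta\,,\qquad\|\chi Y_1/\sqrt n-f\|_2\le\delta\,.
\]
\end{lem}
\begin{proof}
The primes $p\le n$ contribute $O(\sqrt n/\log n)$ to $Y_1$, so we discard them. View the complex vectors indexed by the primes with $b<\log p\le K_*$ as a real Euclidean space. Define a linear map from it to the real space $L^2(m)$ by $Bv:=\sqrt2\,\Re\sum a_pv_pp^{-ih}$, so that $Y_1=BU$. With $\eta:=n^{-1/20}$, let
\[
Q:=\min_v\big\{|v|^2+\eta^{-1}\|Y_1-Bv\|_2^2\big\}=\la U,\Sigma U\ra\,,\qquad\Sigma:=B^*B(B^*B+\eta)^{-1}\,.
\]
Here $0\le\Sigma\le1$ and $\operatorname{tr}\Sigma\le2\eta^{-1}\sum_{\log p\le K_*}a_p^2=o(n)$. Let $g$ be an auxiliary standard Gaussian vector and fix $t\in(0,1)$. By (F1),
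\[
\bbE^*e^{tQ}=\bbE_g\bbE^*e^{\sqrt{2t}\la\Sigma^{1/2}g,U\ra}\le\bbE_ge^{t\la g,\Sigma g\ra/2}=\det(1-t\Sigma)^{-1/2}\le\exp\frac{\operatorname{tr}\Sigma}{2(1-t)}=e^{o(n)}\,.
\]
Take $k:=\lfloor t\lambda nb\rfloor$. Since $[Q]\le Ce^{2K_*}$ and $kK_*=o(\log T)$, Lemma~\ref{l:transfer} gives $\bbE Q^k\le k!\,t^{-k}e^{o(n)}+1$. Hence $\bbP(Q>\lambda nb)\le\exp(-(t\lambda-o(1))nb)$. As $t<1$ is arbitrary, it remains to construct $f$ when $Q\le\lambda nb$.

Take the minimizing vector, conjugate it and absorb the factors $a_p\sqrt p\le1$. We obtain $v$ with $|v|^2\le\lambda nb$ such that
\[
\|Y_1-\sqrt2\,\Re G\|_2^2\le\eta\lambda nb=o(n)\,,\qquad G(h):=\sum_{\log p>b}v_p\,p^{-1/2+ih}\,.
\]
Let $H(h):=\sum v_p\sqrt{\log p/p}\;p^{ih}$. By Lemma~\ref{l:bessel}, $\|\chi H\|_2\le(1+o(1))|v|$. For $k\in\bbZ$ set
\[
c_k:=\wh{\chi G}(k)=\sum_p\frac{v_p}{\sqrt p}\,\wh\chi(k-\log p)\,,\qquad
e_k:=\sum_p\frac{|v_p|\sqrt{\log p/p}}{(1+|k-\log p|)^2}\,.
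\]
By~\eqref{e:pnt}, $\sum_p\frac{\log p}p(1+|k-\log p|)^{-2}\le C$. The Cauchy--Schwarz inequality then gives $\sum_ke_k^2\le C|v|^2$.

We have $|\wh\chi(\xi)|\le C(1+|\xi|)^{-3}$. For $k\ge1$ and $\log p>b$ we also have $|\sqrt{k/\log p}-1|\le|k-\log p|/b$. Therefore $|\sqrt k\,c_k-\wh{\chi H}(k)|\le Ce_k/b$, and
\begin{equation}\label{e:ck}
\sum_{k\ge1}k|c_k|^2\le(1+o(1))|v|^2\,.
\end{equation}
For $k<q$ we have $|k-\log p|\ge\sqrt b$, whence $|c_k|\le Ce_k/b$. With~\eqref{e:ck} this shows that the sum of $|c_k|^2$ over $k\notin[q,b^2]$ is at most $C|v|^2/b^2=o(n)$. Now let
\[
f(h):=\sqrt{2/n}\ \Re\sum_{q\le k\le b^2}c_ke^{ikh}\,.
\]
Then $\|\chi Y_1/\sqrt n-f\|_2=o(1)$, and $\cE(f)\le n^{-1}\sum_{k\ge1}k|c_k|^2\le(\lambda+o(1))q$. Finally $|f'|\le Cb^2\sqrt{\cE(f)}\le n$.
\end{proof}

Conversely, every such profile can be produced at the expected cost, once it is compressed so that its spectrum lies above $b$.

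\begin{lem}\label{l:lower}
Let $f\in\cT_q$ and $\epsilon,\delta>0$ be fixed, and let $M:=\lceil(1+\epsilon)b/q\rceil$. Under both $\bbP$ and $\bbP^*$, the event $\{\|Y_1/\sqrt n-f(M\cdot)\|_2\le\delta\}$ has probability at least
\[
\exp\big(-\big((1+\epsilon)\cE(f)/q+o(1)\big)nb\big)\,.
\]
\end{lem}
\begin{proof}
Write $f=\sqrt2\,\Re\sum_{k\ge q}c_ke^{-ikh}$, so that $\cE(f)=\sum k|c_k|^2$. By truncating the Fourier transform of the indicator of $[0,2\pi]$, we find a continuous compactly supported $\phi$ with $\int|\phi|^2\le1$ such that $\psi(h):=\int\phi(\xi)e^{-i\xi h}\rmd\xi$ is as close to $1$ in $L^2(m)$ as we wish. We fix $\phi$ so that, for every $M$, the function $F:=\sqrt2\,\Re(\psi\sum c_ke^{-ikMh})$ satisfies $\|F-f(M\cdot)\|_2\le\delta/2$. Define
\[
v_p:=\sqrt n\,\frac{\log p}{\sqrt p}\sum_kc_k\,\phi(\log p-kM)\,,\qquad S:=2\Re\sum_p\overline v_pU_p\,.
\]
The terms in the sum over $k$ have disjoint supports, and $v_p\ne0$ only if $cn^{1+\epsilon}\le p\le n^C$. Hence $\max|v_p|\to0$, and $a_p\sqrt p\to1$ uniformly over these primes. By~\eqref{e:pnt}, uniformly in $h$,
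\begin{gather*}
\sum_pv_pp^{-1/2-ih}=\sqrt n\Big(\psi(h)\sum_kc_ke^{-ikMh}+o(1)\Big)\,,\\
\sum_p|v_p|p^{-1/2}\le C\sqrt n\,,\qquad|v|^2\le(1+o(1))\,nM\cE(f)\,.
\end{gather*}

Under $\bbQ\propto e^S\bbP^*$ the $U_p$ are independent, with means $v_p(1+O(|v_p|^2))$. Also $\log\bbE^*e^S=(1+o(1))|v|^2$. Let $V:=\|Y_1/\sqrt n-F\|_2^2$, and let ${\rm Ent}=\bbE_\bbQ S-\log\bbE^*e^S$ be the relative entropy of the tilt. Then
\begin{equation}\label{e:tilt}
{\rm Ent}\le(1+o(1))|v|^2+o(1)\,,\qquad\bbE_\bbQ V\le\frac2n\sum_{\log p\le K_*}\frac1p+o(1)=o(1)\,.
\end{equation}

The same estimates hold for $\bbQ\propto e^S\bbP$. Indeed, $[S]\le n^C$ and $[V]\le Ce^{K_*}$. The Taylor polynomial of $e^S$ of degree $D:=\lfloor\sqrt N\rfloor$ approximates it uniformly to within $e^{-D}$. Since $K_*=o(D)$ and $DK_*=o(\log T)$, Lemma~\ref{l:transfer} gives $\bbE[e^SR]=\bbE^*[e^SR]+o(1)$ for $R=1$, $S$ and $V$. As $\bbE^*e^S\ge1$, the bounds~\eqref{e:tilt} carry over.

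In either case the event $E$ in the lemma has $\bbQ(E)\to1$. By the entropy inequality, its probability before tilting is at least $\exp(-({\rm Ent}+\log2)/\bbQ(E))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1} for Model Z]
Take $L=n^{-1/4}\log T$. The exceptional event in Proposition~\ref{p:Z1} is negligible at speed $nb$, so we may work on its complement. Choose $\chi$ with $m(\chi\ne1)\le\delta/2$, and let $f$ be given by Lemma~\ref{l:upper}. On $\{\chi=1\}$ the functions $X/\sqrt n$ and $f+Y_2/\sqrt n$ differ by at most $\delta+o(1)$ in $L^1$. Proposition~\ref{p:Z1} thus gives $d(\mu,\nu*\cL(f))\le4\delta$. Since $\IZ(\nu*\cL(f))\le\lambda+\delta$, this proves~\eqref{e:U}.

For~\eqref{e:L}, note that $f(M\cdot)$ is $n$-Lipschitz and has law $\cL(f)$. So the event of Lemma~\ref{l:lower} implies $d(\mu,\nu*\cL(f))\le4\delta$. Now let $\epsilon\to0$.
\end{proof}

\subsection{The Circular Ensemble}
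\begin{lem}\label{l:laplace}
Fix $r_0\in(0,1)$ and a finite signed measure $\pi$ on $[0,2\pi]$, and let $S:=\int X_{r_0}\rmd\pi$. Then
\[
n^{-1}\log\bbE e^{\sqrt nS}\longrightarrow v/2\,,\qquad v:=\sum_{k\ge1}\frac{r_0^{2k}}k\Big|\int e^{ikh}\pi(\rmd h)\Big|^2 .
\]
\end{lem}
\begin{proof}
We have $|S|\le C\sqrt\cH$. So for $0\le a\le\sqrt n$, Lemma~\ref{l:energy} applies to the law proportional to $e^{aS}\bbP$, whose expectation we denote by $\bbE_a$. By~\eqref{e:ibp} with $F=e^{aS}$,
\[
\bbE_aS=\bbE_a\int R_{r_0}\rmd\pi+a\,\bbE_a\iint\cD_{r_0,h}X_{r_0}(h')\,\pi(\rmd h)\pi(\rmd h')\,.
\]
As $r_0$ is fixed, $\sup|R_{r_0}|\le C\Theta$. By~\eqref{e:kernel}, the double integral equals $N^{-1}\sum_j\kappa(\theta_j)$ for a fixed real analytic $\kappa$ with mean $v$. It is therefore $v+O(\sqrt\cH/N)$. Thus $\bbE_aS=av+O(1)$, and we integrate over $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1} for Model C]
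For a fixed $k_0$ let $g:=n^{-1/2}\sum_{|k|\le k_0}\wh X(k)e^{ikh}$. Let $\psi\in\cT_1$ have degree at most $k_0$. Lemma~\ref{l:laplace} shows that
$n^{-1}\log\bbE\exp(n\int g\psi\,\rmd m)\to\frac14\sum_{k\ne0}|\wh\psi(k)|^2/|k|$.
By the G\"artner--Ellis theorem~\cite{DZ}, $g$ satisfies the large deviation principle with speed $n$ and rate $\cE$, on the elements of $\cT_1$ of degree at most $k_0$.

Fix $\lambda,\delta>0$. Take a constant $K$ so large that $cK/\log K>\lambda$ in Proposition~\ref{p:C}, and let $s=e^{-1/K}$. By Jensen's inequality, rotation invariance and Lemma~\ref{l:laplace},
\[
\bbE\exp\big(\sqrt n\,\|X_{\sqrt s}\|_1\big)\le\bbE\exp\big(\sqrt n\,|X_{\sqrt s}(0)|\big)\le e^{Cn}\,.
\]
So outside an event of probability $e^{-\lambda n}$ we have $|\wh X_s(k)|\le(C+\lambda)\sqrt n\,s^{|k|/2}$ for all $k$. Let $g_s$ be obtained from $g$ by multiplying the $k$-th coefficient by $s^{|k|}$. For all large fixed $k_0$, Proposition~\ref{p:C} with $u=0$ now yields
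\begin{equation}\label{e:Cfinal}
\bbP\big(d(\mu,\nu*\cL(g_s))>2\delta\big)\le2e^{-\lambda n}\,.
\end{equation}
Since $\cE(g_s)\le\cE(g)$, this and the principle for $g$ give~\eqref{e:U}. For~\eqref{e:L} take $\lambda>\cE(f)$, take $K$ so large that $\|f_s-f\|_2\le\delta$, and take $k_0\ge\deg f$. Then combine~\eqref{e:Cfinal} with $\bbP(\|g-f\|_2<\delta)\ge e^{-(\cE(f)+o(1))n}$.
\end{proof}

\section{Proof of Theorem~\ref{t:2}}\label{s:5}
Fix $u\in(0,1)$, let $K=N^u$, and let $X^\lo$ be as in Section~\ref{s:3}. The lower bound requires that $X^\lo$ can be held near a given profile at a cost smaller than the error in Propositions~\ref{p:C} and~\ref{p:Z2}.

\begin{lem}\label{l:ball}
In the setting of Theorem~\ref{t:2}, let $f\in\cT_1$ and $\delta>0$. Put $M:=1$ in Model C and $M:=\lceil2\log n\rceil$ in Model Z. Then
\[
\bbP\big(\|X^\lo/\sqrt n-f(M\cdot)\|_2\le\delta\big)\ge e^{-o(K)}\,.
\]
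\end{lem}

\begin{proof}[Proof for Model C]
We use the representation of Killip and Nenciu~\cite{KN}, in the form recalled in~\cite[Section 3]{CMNN}. Let $\gamma_0,\dots,\gamma_{N-1}$ be independent. For $k\le N-2$ let $\gamma_k$ have density $\frac{\beta(k+1)}{2\pi}(1-|z|^2)^{\beta(k+1)/2-1}$ on the unit disc, and let $\gamma_{N-1}$ be uniform on the circle. Set $\Phi_0=\Phi_0^*=1$ and
\[
\Phi_{k+1}=z\Phi_k-\overline\gamma_k\Phi_k^*\,,\qquad\Phi_{k+1}^*=\Phi_k^*-\gamma_kz\Phi_k\,.
\]
Then $\Phi_N^*$ has the law of $\Phi$, and we identify the two. The functions $B_k:=z\Phi_k/\Phi_k^*$ are bounded by $1$ in the disc, and
\begin{equation}\label{e:szego}
\log\Phi_{k+1}^*=\log\Phi_k^*+\log(1-\gamma_kB_k)\,,\qquad B_{k+1}=z\,\frac{B_k-\overline\gamma_k}{1-\gamma_kB_k}\,.
\end{equation}
We also use two facts from~\cite[Section 1.7]{Sim}. Any polynomial of degree at most $l$ which equals $1$ at the origin and has no zero in the closed disc is $\Phi_l^*$ for some coefficients $\gamma_0^0,\dots,\gamma_{l-1}^0$ in the open disc. These satisfy $\prod_k(1-|\gamma_k^0|^2)^{-1}=\|1/\Phi_l^*(e^{ih})\|_2^2$.

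Write $f(h)=\sqrt\beta\,\Re(\omega g(e^{ih}))$, where $g$ is a polynomial with $g(0)=0$. Choose a Taylor polynomial $P$ of $e^g$ which has no zero in the closed disc and satisfies $\sqrt\beta\,|\log P-g|\le\delta/2$ there. The polynomial $P_n:=P^{\lfloor\sqrt n\rfloor}$ has degree $l\le C\sqrt n$, and $|P_n|\ge e^{-C\sqrt n}$ on the closed disc. Its coefficients therefore satisfy $1-|\gamma_k^0|^2\ge e^{-C\sqrt n}$. Let $K':=\lceil K/n^2\rceil$, put $\gamma_k^0:=0$ for $l\le k<K'$, and let
\[
E:=\big\{|\gamma_k-\gamma_k^0|\le1/N\text{ for all }k<K'\big\}\,.
\]
Each of these conditions has probability at least $e^{-Cn}$, so $\bbP(E)\ge e^{-CnK'}=e^{-o(K)}$. On $E$, induction gives $|\Phi_l^*-P_n|\le l2^l/N$ in the disc, and~\eqref{e:szego} gives $|\log\Phi_{K'}^*-\log\Phi_l^*|\le2K'/N$. Hence $\log\Phi_{K'}^*=\lfloor\sqrt n\rfloor\log P+o(1)$ uniformly in the disc.

Now condition on $\gamma_0,\dots,\gamma_{K'-1}$, write $\bbE'$ for the conditional expectation, and fix $z$ with $|z|=s$. Let $e_k:=\bbE'|B_k(z)|^2\le1$. By rotation invariance the increments $\log(1-\gamma_kB_k(z))$ are martingale differences, with second moments at most $2e_k\bbE|\gamma_k|^2$. For $k\le N-2$ we have $\bbE|\gamma_k|^2\le C/k$. Moreover
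\[
1-\frac{|B_{k+1}|^2}{s^2}=\frac{(1-|B_k|^2)(1-|\gamma_k|^2)}{|1-\gamma_kB_k|^2}\,,
\]
and the average of $|1-\gamma_kB_k|^{-2}$ over the argument of $\gamma_k$ is at least $1$. So $e_{k+1}\le s^2(e_k+C/k)$. Dividing by $k$ and summing, we get $(1-s^2)\sum_{K\le k<N}e_k/k\le C/K$. Consequently
\[
\bbE'\big|\log\Phi_N^*(z)-\log\Phi_{K'}^*(z)\big|^2\le C+C\sum_{K'\le k<K}\frac1k\le C\log n\,.
\]
We integrate over $z=se^{ih}$ and use Markov's inequality and $s\to1$. This shows that, given $E$, the event in the lemma has probability tending to $1$.
\end{proof}

\begin{proof}[Proof for Model Z]
The parameters are those of~\eqref{e:param}. Let $a:=K/n$ and
\[
Z:=\exp\big(-\tfrac a2\|X^\lo-\sqrt nf(M\cdot)\|_2^2\big)\,.
\]
We have $Z\le1$, and $Z\le e^{-\delta^2K/2}$ outside the event in the lemma. So it suffices to prove that $\bbE Z\ge e^{-o(K)}$.

Let $g$ be a white noise on the real space $L^2(m)$. Define a nonnegative operator $\Sigma$ of finite rank by
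$\la g,\Sigma g\ra:=\sum_{\log p\le K}a_p^2|\wh g(\log p)|^2$.
Each $|\wh g(\xi)|^2$ has mean $1$, so $\operatorname{tr}\Sigma\le n$. Recall that a nonnegative Gaussian quadratic form exceeds $x$ times its mean with probability at most $2e^{-x/4}$. We have
$Z=\bbE_g\exp(i\sqrt a\la g,X^\lo-\sqrt nf(M\cdot)\ra)$,
and $\sqrt a\la g,X^\lo\ra=\Re\sum v_pU_p$ with $|v|^2=2a\la g,\Sigma g\ra$. This exceeds $D/50$ with probability at most $2e^{-cnK}$. By part~2 of Lemma~\ref{l:transfer}, $|\bbE Z-\bbE^*Z|\le e^{-K}$.

Write $X^\lo=Y_1+Y'$. By independence,
\[
\bbE^*Z\ge\bbE^*\exp\big(-a\|Y_1-\sqrt nf(M\cdot)\|_2^2\big)\ \bbE^*\exp\big(-a\|Y'\|_2^2\big)\,.
\]
By Lemma~\ref{l:lower} with $q=\epsilon=1$, the first factor is at least $\exp(-\delta'^2K-Cn\log n)$ for every $\delta'>0$. It is thus $e^{-o(K)}$.

The second factor equals $\bbE_g\prod_{K_*<\log p\le K}\bbE^*\cos(x_p\Re U_p)$, where $x_p:=2\sqrt a\,a_p|\wh g(\log p)|$. For $0\le x\le1$ we have $\bbE^*\cos(x\Re U_p)\ge1-x^2/4\ge e^{-x^2/2}$. The probability that some $x_p$ exceeds $1$ is at most $\sum_{\log p>K_*}2e^{-p/(16a)}\le e^{-N}$. So the second factor is at least
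\[
\bbE_g\,e^{-2a\la g,\Sigma g\ra}-2e^{-N}=\det(1+4a\Sigma)^{-1/2}-2e^{-N}\,.
\]
We bound the determinant by Hadamard's inequality in the real trigonometric basis. By~\eqref{e:pnt}, a diagonal entry of $\Sigma$ at frequency $k\ge0$ is at most $C\sum_{1\le j\le K+1}j^{-1}(1+|j-k|)^{-2}$. This is at most $C/(k+1)$ for all $k$, and at most $Cn/k^2$ for $k>3K$. Hence
\[
\log\det(1+4a\Sigma)\le2\sum_{0\le k\le3K}\log\Big(1+\frac{Ca}{k+1}\Big)+\frac{Can}K\le Ca\log n=o(K)\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:2}]
Convolution with a Gaussian law is continuous on $\cM$, so the sets $\cM_u:=\{\nu_{1-u}*\rho:\rho\in\cM\}$ are compact. Choose $u'\in(u,1)$ with $u'<\inf_FJ$. Then $F$ is at positive distance from $\cM_{u'}$. Proposition~\ref{p:C} or~\ref{p:Z2}, with $K=N^{u'}$, gives $\bbP(\mu\in F)\le\exp(-cN^{u'})\le\exp(-N^u)$.

For the lower bound, observe that $\{\cL(f):f\in\cT_1\}$ is dense in $\cM$. Indeed, the laws of step functions are dense. A step function can be given mean zero by a change on a set of small measure, and it can then be approximated in $L^2(m)$ by elements of $\cT_1$. Since $G$ is open and meets $\cM_u$, it contains a closed ball of some radius $2\delta$ around $\nu_{1-u}*\cL(f)$, for some $f\in\cT_1$. By Lemma~\ref{l:ball} and Proposition~\ref{p:C} or~\ref{p:Z2}, now with $K=N^u$,
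\[
\bbP(\mu\in G)\ge e^{-o(K)}-e^{-cK}\ge e^{-K}\,.\qedhere
\]
\end{proof}

\section{Proof of Proposition~\ref{p:rate} and Corollary~\ref{c:sets}}\label{s:6}
\begin{proof}[Proof of Proposition~\ref{p:rate}]
Replacing $(q,f)$ by $(Mq,f(M\cdot))$ changes neither $\cL(f)$ nor $\cE(f)/q$. So any two competitors $f_1,f_2$ in the definition of $\IZ$ may be taken in the same class $\cT_q$. Let $\chi$ be a real trigonometric polynomial of degree $l$. For each $h$ let $f^{(h)}:=\chi(h)f_1+(1-\chi(h))f_2\in\cT_q$, and put $F_M(h):=f^{(h)}(Mh)$. For $M>2l$ we have $F_M\in\cT_{Mq-l}$, and its spectrum splits into disjoint blocks around the multiples of $M$. As $M\to\infty$, Parseval's identity and the equidistribution of $(h,Mh)$ give
\begin{equation}\label{e:homog}
\frac{\cE(F_M)}{Mq-l}\longrightarrow\int\frac{\cE(f^{(h)})}q\,m(\rmd h)\,,\qquad\cL(F_M)\Longrightarrow\int\cL(f^{(h)})\,m(\rmd h)\,.
\end{equation}
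Both limits are continuous in $\chi\in L^2(m)$. Letting $\chi$ tend to the indicator of an interval and using lower semicontinuity, we obtain convexity.

Next take $q=1$, $f_1=\cos$ and $f_2=0$. Let $\chi$ tend in $L^2(m)$ to a function distributed as the length of a planar Gaussian vector with law $\nu_{s-1}\otimes\nu_{s-1}$. The limits in~\eqref{e:homog} become $\frac12\|\chi\|_2^2=s-1$ and $\nu_{s-1}$. Thus $\IZ(\nu_s)\le s-1$, and~\eqref{e:var} is the reverse inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sets}]
Let $F:=\{\rho:\rho(\overline A)\ge\alpha\}$ and $G:=\{\rho:\rho(A^\circ)>\alpha\}$.

(a) These sets are closed and open in $\cP$. A measure of finite rate lies in $\cM_0$, and so has no atoms. Hence $\inf_FI=I(A,\alpha)$ and $\inf_GI=I(A,\alpha+)$, and the limit follows from Theorem~\ref{t:1}. It is positive, since $I$ is good and vanishes only at $\nu\notin F$. It is finite, since $\alpha<\alpha_A$ and $\{\cL(f):f\in\cT_1\}$ is dense. By Proposition~\ref{p:rate}, $\IZ(A,\cdot)$ is convex, and therefore continuous on $(\nu(A),\alpha_A)$.

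(b) As $\alpha_A<1$, the set $A$ is bounded, so $F$ and $G$ are closed and open in $\cM$. The function $u\mapsto\sup_x\nu_{1-u}(A-x)=\max_{\rho\in\cM_u}\rho(A)$ is continuous on $[0,1)$, equals $\alpha_A$ at $0$, and tends to $1$ as $u\to1$. It is strictly increasing. Indeed, for $u<u'$ the function $x\mapsto\nu_{1-u}(A-x)$ is a Gaussian average of $x\mapsto\nu_{1-u'}(A-x)$, and both vanish at infinity. It follows that $\inf_FJ=\inf_GJ=\wt J(A,\alpha)\in(0,1)$, and Theorem~\ref{t:2} applies.
\end{proof}

\end{document}
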